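\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bc}{\mathbf c}
\newcommand{\br}{\mathbf r}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\mm}{\mathbf m}
\newcommand{\amp}{\mathsf a}

\begin{document}

\title[An exponent below $6/5$]{An exponent below $6/5$ for $\GL(3)\times\GL(2)$ $L$-functions in the $\GL(2)$ spectral aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

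\section*{Abstract}
For a fixed Hecke--Maass cusp form $\pi$ on $\SL(3,\Z)$, not necessarily self-dual, and a Hecke cusp form $f$ of level one with weight or spectral parameter $k$, we show that
\[
L(1/2,\pi\times f)\ll_{\pi,\eps}k^{\frac65-\frac1{2520}+\eps}.
\]

\section{Introduction}

The functional equation bounds the central value of an automorphic $L$-function by essentially the fourth root of its analytic conductor. The subconvexity problem asks for a smaller power, and the Lindel\"of hypothesis predicts that every positive power is admissible. In degrees one and two the sixth root, known as the Weyl bound, has been reached in many cases. The same is true for Rankin--Selberg and triple products on $\GL(2)$ in the spectral aspect of one factor \cite{BJN}. Much less is known once a cusp form on $\GL(3)$ is involved.

Our subject is the degree six $L$-function
\[
L(s,\pi\times f)=\sum_{n,r\ge1}\frac{\lambda_\pi(n,r)\lambda_f(n)}{(nr^2)^s},\qquad \Re s>1,
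\]
where $\pi$ is a fixed form on $\SL(3,\Z)$ and the form $f$ on $\SL(2,\Z)$ has large weight or spectral parameter $k$. Convexity gives $L(1/2,\pi\times f)\ll k^{3/2+\eps}$. For self-dual $\pi$ and Maass forms $f$, Li \cite{Li} obtained the exponent $11/8$. It was lowered to $4/3$ by McKee--Sun--Ye \cite{MSY}, to $6/5$ by Lin--Nunes--Qi \cite{LNQ} and to $8/7$ by Dasgupta--Leung--Young \cite{DLY}. These proofs need the central values to be non-negative.

For general $\pi$ the first subconvex exponent, $3/2-1/51$, is due to Kumar \cite{Ku}, who adapted the delta method of Munshi \cite{Mu}. For Maass forms, Huang \cite{Hu} reached $27/20$, and very recently Han \cite{Han} proved the following.

\begin{thm}[A. Han]
If $f$ is a Hecke--Maass cusp form for $\SL(2,\Z)$ with eigenvalue $1/4+k^2$, then $L(1/2,\pi\times f)\ll_{\pi,\eps}k^{9/7+\eps}$.
\end{thm}

We improve on these bounds for general $\pi$ by a different method.

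\begin{theorem}\label{main}
Fix a Hecke--Maass cusp form $\pi$ for $\SL(3,\Z)$. Let $f$ be a Hecke cusp form for $\SL(2,\Z)$, either holomorphic of weight $k$ or Maass with eigenvalue $1/4+k^2$, $k\ge1$. For every $\eps>0$,
\[
L(1/2,\pi\times f)\ll_{\pi,\eps}k^{\frac65-\frac1{2520}+\eps}.
\]
\end{theorem}

\begin{remark}
(1) The form $\pi$ need not be self-dual or tempered. Holomorphic and Maass forms are treated together.

(2) The proof applies unchanged at $1/2+it$ for fixed $t$, since the factor $(nr^2/N)^{-it}$ can be absorbed in the weight function of Lemma \ref{afe}.

(3) The Weyl bound $k^{1+\eps}$ is not reached. For self-dual $\pi$ and Maass $f$, the bound of \cite{DLY} remains stronger than ours.
\end{remark}

The proof has two parts. We first write the $L$-value as a period, average it over a large box in a Borel subgroup, and remove $\pi$ by Cauchy's inequality. The off-diagonal terms turn out to be matrix coefficients of Fourier integral operators, and bounding each by its norm would give the exponent $6/5$. We then find arithmetic progressions among these operators and apply van der Corput's differencing to the operators themselves. The final saving comes from the uncertainty principle.

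The first part is a group-theoretic relative of Jutila's Farey dissection \cite{Ju}. It draws on the period methods of Bernstein--Reznikov \cite{BR}, Venkatesh \cite{Ve} and Blomer--Jana--Nelson \cite{BJN}, and on the microlocal viewpoint of Nelson--Venkatesh \cite{NV}. Scalar van der Corput estimates were applied to off-diagonal terms for $\GL(2)$ by Holowinsky--Munshi--Qi \cite{HMQ}.

\medskip
\noindent\textbf{Notation.} We put $e(x)=e^{2\pi ix}$ and assume that $k$ is large. Implied constants may depend on $\pi$. We write $A\lle B$ if $A\ll_\eps k^\eps B$ for every $\eps>0$. \emph{Negligible} means $O_A(k^{-A})$ for every $A$. An \emph{amplitude} is a smooth function supported in a fixed compact set, each of whose derivatives is $O(1)$. The $e_j$ are the standard column vectors and the $E_{ij}$ are the matrix units. We set
\[
G=\SL(3,\R),\quad\Gamma=\SL(3,\Z),\quad H=\SL(2,\R),\quad\Gamma_H=\SL(2,\Z),
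\]
and embed $\GL(2)$ in the upper left corner of $\GL(3)$. The group of upper triangular matrices is $B$. Its elements in $G$ with positive diagonal form the group $B^+$, which carries right Haar measure $db$.

\section{Preliminaries}

\subsection{Cusp forms on $\GL(2)$}
Let $\sigma$ be the representation of $\mathrm{PGL}(2,\R)$ attached to $f$. It is tempered, with Casimir eigenvalue $\Omega=\frac k2(\frac k2-1)$ or $\Omega=-\frac14-k^2$. Write
\[
\Omega=\varsigma(2\pi T)^2,\qquad\varsigma=\pm1,\qquad T\asymp k.
\]
Put $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $a(y)=\diag(y,1)$. We use the Whittaker model with $W(n(x)g)=e(-x)W(g)$, and identify $W$ with the function $W(y)=W(a(y))$. Every function in $C_c^\infty(\R^\times)$ arises, and $\int|W(y)|^2d^\times y$ is the invariant norm. The subgroups $n(x)$, $a(e^x)$, $n(x)^t$ have the generators
\begin{equation}\label{gen}
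-2\pi iy,\qquad y\partial_y,\qquad\frac{i}{2\pi y}(\Omega-y^2\partial_y^2).
\end{equation}
The cusp form on $\Gamma_H\backslash H$ attached to $W$ is
\[
u_W(h)=\sum_{m\ne0}\lambda_f(|m|)|m|^{-1/2}W(a(m)h).
\]
By Deligne's bound and \cite[Lemma 1]{Iw}, for each fixed $A>0$,
\begin{equation}\label{RS}
\sum_{m\le x}|\lambda_f(m)|^2\lle x^{1+A}\qquad(x>0).
\end{equation}
Call $W$ a \emph{bump vector} if $\eta\mapsto W(T\eta)$ is an amplitude on $(0,\infty)$. By \eqref{gen}, its Lie derivatives of order $j$ have norm $O(T^j)$. If all Sobolev norms of a vector are negligible, the Fourier expansion shows that its cusp form is negligible and decays rapidly in the cusp. Such vectors will be discarded.

\begin{lemma}\label{siegel}
Let $W$ be a bump vector and $\mathcal B\subset\R^2$ a symmetric convex body of diameter $d$. For each fixed $A>0$,
\[
\int_{\Gamma_H\backslash H}|u_W(h)|^2\,\#\{0\ne\mm\in\Z^2:h^{-1}\mm\in\mathcal B\}\,dh\lle(Td^2)^A\operatorname{vol}(\mathcal B).
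\]
In particular $\|u_W\|_2\lle1$.
\end{lemma}

\begin{proof}
Summing over the bodies $\mathcal B/j$, we may count primitive $\mm$ only. Let $k_\theta$ be the rotation by $\theta$ and $r(\theta)$ the radius of $\mathcal B$ in the direction $k_\theta^{-1}e_1$. By unfolding and Parseval's identity, the integral is a constant times
\[
\int_0^{2\pi}\!\!\int_{r(\theta)^{-2}}^\infty\sum_{m\ne0}\frac{|\lambda_f(|m|)|^2}{|m|}|W(a(my)k_\theta)|^2\frac{dy\,d\theta}{y^2}
=\int_0^{2\pi}\!\!\int_\R|W(a(y)k_\theta)|^2\!\!\sum_{m\le|y|r(\theta)^2}\!\!|\lambda_f(m)|^2\frac{dy\,d\theta}{y^2}.
\]
Now use \eqref{RS} and the bound $\int|W(a(y)k_\theta)|^2|y|^Ad^\times y\ll T^A$, which follows from the bounds on Lie derivatives. For the last claim take a disc of radius $2$.
\end{proof}

Next we describe $u_W$ on small boxes. For $y\in\R^3$ with $|y|\le1$ and small $\delta$, put
\[
h_\delta(y)=\begin{pmatrix}*&-\delta y_1\\ \delta y_2&1-\delta^2y_3\end{pmatrix}\in H.
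\]

\begin{lemma}\label{wkb}
There are $\delta_0>0$ and a smooth real function $\Phi(y,\eta;\delta)$, defined for $|y|\le1$, $\frac14\le\eta\le4$ and $0\le\delta\le\delta_0$, with
\[
\Phi(y,\eta;0)=y_1\eta+\varsigma y_2/\eta,
\]
such that the following holds. Let $W$ be a bump vector supported in $[T,2T]$, let $T^{-1/2}\le\delta\le\delta_0$, and put $K=T\delta$. Up to a negligible error,
\[
u_W(hh_\delta(y))=K^{1/2}\int F_h(\eta)\,e(K\Phi(y,\eta;\delta))\,\amp(y,\eta)\,d\eta .
\]
Here $\amp$ has bounded derivatives and is supported in $\frac12\le\eta\le3$, and for some bump vector $W^\sharp$,
\[
\|F_h\|_2^2\ll\int_{|r|\ll1}|u_{W^\sharp}(hn(\delta r))|^2dr.
\]
\end{lemma}

\begin{proof}
By \eqref{gen}, the function $g(r,\eta)=(\sigma(n(\delta r)^t)W)(T\eta)$ solves
\[
\partial_rg=2\pi iK\big(\varsigma/\eta+\delta^2\eta\,\mathsf p^2\big)g,\qquad\mathsf p=(2\pi iK)^{-1}\partial_\eta.
\]
We apply the WKB construction \cite[Chapter 10]{Zw}. The characteristics of the eikonal equation
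\[
\Theta_r=\varsigma/\eta+\delta^2\eta\Theta_\eta^2,\qquad\Theta(0,\eta)=0,
\]
have speed $O(\delta^2)$. For small $\delta_0$ it therefore has a solution for $|r|\le2$, smooth also in $\delta$, which equals $\varsigma r/\eta$ at $\delta=0$. The transport equations give a solution $e(K\Theta)\times(\text{amplitude})$ with a compactly supported negligible defect. By Duhamel's formula it differs from $g$ by a negligible vector.

With $d=1-\delta^2y_3$ we have $h_\delta(y)=n(-\delta y_1/d)\diag(1/d,d)\,n(\delta y_2/d)^t$. So, up to a negligible vector, $(\sigma(h_\delta(y))W)(T\eta)$ equals
\[
g_y(\eta)=e(K\Phi)\amp,\qquad\Phi=y_1\eta/d+\Theta(y_2/d,\eta/d^2).
\]
Choose $W^\sharp$ equal to $1$ on $[T/2,3T]$. By Fourier inversion, $g_y$ represents the vector $K\int\widehat{g_y}(Kr)\sigma(n(-\delta r))W^\sharp dr$. Integration by parts lets us insert a fixed compactly supported cutoff $\chi(r)$. The lemma follows with
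\[
F_h(\eta)=K^{1/2}\int\chi(r)u_{W^\sharp}(hn(-\delta r))e(-Kr\eta)\,dr
\]
and Plancherel's theorem.
\end{proof}

\subsection{Cusp forms on $\GL(3)$}
The archimedean component of $\pi$ is unitary, generic and spherical. It is thus realised, by left translation, on the functions $v$ on $\GL(3,\R)$ with
\[
v(gb)=|b_{11}|^{\mu_1-1}|b_{22}|^{\mu_2}|b_{33}|^{\mu_3+1}v(g)\qquad(b\in B).
\]
Here $\sum\mu_j=0$ and $\Re\mu=(0,-\nu,\nu)$ with $0\le\nu<1/2$, and $\mu_3-\mu_2=2\nu$ if $\nu>0$. Let $\varphi_v$ be the corresponding cusp form on $\Gamma\backslash G$ and $W_v$ its Whittaker function. Put
\[
\bar n(x)=\begin{pmatrix}1&0&0\\x_1&1&0\\x_3&x_2&1\end{pmatrix},\qquad
g_0=\begin{pmatrix}0&1&0\\-1&0&1\\1&0&0\end{pmatrix},\qquad z=\diag(X^{1/6},X^{1/6},X^{-1/3}),
\]
where $X>0$. Up to a constant, $\|\varphi_v\|_2^2$ equals $\int|v(\bar n(x))|^2dx$ if $\nu=0$. If $\nu>0$ it equals
\begin{equation}\label{norm}
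\iint v(\bar n(x_1,x_2,x_3))\,\overline{v(\bar n(x_1,x_2',x_3))}\,|x_2-x_2'|^{2\nu-1}dx\,dx_2'.
\end{equation}
The map $(h,b)\mapsto hg_0b$ is an open embedding of $H\times B^+$ in $G$, and $dg=dh\,db$ on its image. Rankin--Selberg unfolding \cite[Chapter 12]{Go} gives
\begin{equation}\label{unfoldRS}
\int_{\Gamma_H\backslash H}\varphi_v(zh)u_W(h)\,dh=c_\pi\int_{(1/2+\eps)}L(\tfrac12+s,\pi\times f)Z(s)X^{-s}ds,
\end{equation}
where $c_\pi\neq0$ and $Z(s)=\int_{n(\R)\backslash\GL(2,\R)}W_v(g)W(g)|\det g|^sdg$. The next lemma is a variant of the open orbit formula of Li--Liu--Su--Sun \cite{LLSS}.

\begin{lemma}\label{zeta}
Suppose that $v$ is smooth and supported in $Cg_0B$, with $C\subset H$ compact. Put $W'=\int_Hv(hg_0)\sigma(h^{-1})W\,dh$. Then, up to a non-zero constant independent of $f$,
\[
Z(s)=\gamma(\tfrac12-s+\mu_3,\sigma)\int W'(y)|y|^{s-\mu_2}d^\times y .
\]
\end{lemma}

\begin{proof}
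If the function $h\mapsto v(hg_0)$ is held fixed, both sides are analytic in $(s,\mu)$; see \cite{Ja}. So we put $s'=s-\mu_3$ and assume that all real parts are small, with $0<\Re(\mu_3-\mu_2)<-2\Re s'$.

For $\mathbf p,\mathbf q\in\R^2$, let $v(\mathbf p,\mathbf q)$ be the value of $v$ at a matrix of determinant $\pm1$ whose first two columns are $(\mathbf p,1)$ and $(\mathbf q,0)$. It is homogeneous of degree $\mu_2-\mu_3-1$ in $\mathbf q$, and $v(hg_0)=v(-he_2,he_1)$. Jacquet's integral reads
\[
W_v(g)=|\det g|^{-\mu_3}\iint v\big(\mathbf p,g^{-1}(x,1)^t\big)e(x+e_2^tg\mathbf p)\,d\mathbf p\,dx .
\]
Unfolding the $x$-integral gives
\[
Z(s)=\int_{\GL(2,\R)}W(g)|\det g|^{s'}\int v(\mathbf p,g^{-1}e_2)e(e_2^tg\mathbf p)\,d\mathbf p\,dg.
\]
Substitute $\mathbf p=-he_2$ and $gh=c\,a(y)\mathsf wn(x)$, where $\mathsf w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then $d\mathbf p\,dg=dh\,d^\times y\,dx\,d^\times c$, so that
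\[
Z(s)=\iiint W'(a(y)\mathsf wn(x))|y|^{s'}e(-cx)|c|^{2s'+1+\mu_3-\mu_2}\,d^\times y\,dx\,d^\times c .
\]
By the local functional equation, the $y$-integral is $\gamma(\frac12-s',\sigma)\int W'(y)e(-xy)|y|^{-s'}d^\times y$. Fourier inversion in $x$ then produces $W'(-c)|c|^{-s'-1}$, and the formula follows.

To justify the interchanges, replace $e(e_2^tg\mathbf p)$ by $\int\chi(r)e(re_2^tg\mathbf p)dr$, with a bump function $\chi$ supported near $1$. This turns $e(-cx)$ into $\widehat\chi(cx)$. The $y$-integral of absolute values is $O((1+|x|)^{2\Re s'})$, so the triple integral now converges absolutely in our range. Finally let $\chi$ tend to the point mass at $1$.
\end{proof}

\subsection{Fourier integral operators}\label{fio}
Let $K$ be large and let $\phi(\eta',x,\eta)$ be smooth and real, with $\eta,\eta'\in\R$ and $x\in\R^d$. A point is \emph{stationary} if $\phi_x=0$ there. Suppose that at a stationary point
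\begin{equation}\label{graph}
\det\begin{pmatrix}\phi_{xx}&\phi_{x\eta'}\\ \phi_{\eta x}&\phi_{\eta\eta'}\end{pmatrix}\ne0 .
\end{equation}
Nearby, $\xi=(\eta,-\phi_\eta)$ is then a coordinate on the stationary set, and $\kappa:\xi\mapsto(\eta',\phi_{\eta'})$ is a symplectic map. For an amplitude $\amp$ supported near this point, we call
\[
UF(\eta')=K^{(d+1)/2}\iint e(K\phi)\,\amp\,F(\eta)\,dx\,d\eta
\]
a Fourier integral operator attached to $\kappa$.

\begin{lemma}\label{calculus}
The following statements hold uniformly for all amplitudes and for phases in a compact smooth family.
\begin{enumerate}
\item[(a)] $\|U\|\ll1$ on $L^2(\R)$.
\item[(b)] $U^*$ is attached to $\kappa^{-1}$, and $U_1U_2$ is attached to $\kappa_1\kappa_2$.
\item[(c)] Let $\kappa$ be $C^1$-close to the identity, and define $\psi$ by $\kappa(x+\psi_p,p)=(x,p+\psi_x)$. Up to an operator of negligible norm, and with a new amplitude,
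\begin{equation}\label{KN}
UF(x)=\int e\big(xt+K\psi(x,t/K)\big)\amp(x,t/K)\widehat F(t)\,dt .
\end{equation}
\item[(d)] If $\phi$ depends on a parameter $t$, then $\partial_t(\kappa_t^{-1}\kappa_0)|_{t=0}$ is, up to sign, the Hamiltonian vector field of the restriction of $\phi_t$ to the stationary set.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite[Chapter 8]{GS} and \cite[Chapters 10--11]{Zw}. We indicate why the statements are uniform. In (b) the phases are negated or added. Part (c) is stationary phase with parameters \cite[Theorem 7.7.6]{Ho}, applied to $U(e(Kp\,\cdot))$. Part (a) follows by applying (c) to $U^*U$. For (d), take the exterior derivative of the identity $d\phi=\phi_{\eta'}d\eta'+\phi_\eta d\eta+\phi_tdt$ on the stationary set.
\end{proof}

\section{The set-up and outline of proof}

\begin{lemma}\label{afe}
We have $L(1/2,\pi\times f)\lle1+\sup_{N\le k^{3+\eps}}|S(N)|$, where
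\[
S(N)=\sum_{n,r\ge1}\frac{\lambda_\pi(n,r)\lambda_f(n)}{(nr^2)^{1/2}}V\Big(\frac{nr^2}N\Big)
\]
and $V$ is an amplitude supported in $[1,2]$, which may depend on $N$.
\end{lemma}

\begin{proof}
Apply a dyadic partition of unity to \cite[Theorem 5.3 and Proposition 5.4]{IK}.
\end{proof}

The Rankin--Selberg bound $\sum_{nr^2\le x}|\lambda_\pi(n,r)|^2\ll x$ and \eqref{RS} give $S(N)\lle N^{1/2}$. We may therefore assume that $N\ge T^2$. From now on
\[
X=T^3/N,\qquad W(y)=V(y/T)(y/T)^{\mu_2},\qquad u=u_W,\qquad P=T^{1/5},\qquad Q=T^{101/252}.
\]
Thus $1\lle X\le T$ and $P^2\le Q$. For a function $\omega$ on $B^+$ define
\begin{equation}\label{Qdef}
\cQ(\omega)=\int_{\Gamma_H\backslash H}\ \sum_{\gamma\in\Gamma_H\backslash\Gamma}u(h)\overline{u(h')}\,\omega(\beta)\,dh,\qquad\gamma zhg_0=zh'g_0\beta .
\end{equation}
Only those $\gamma$ are summed for which such $h'\in H$ and $\beta\in B^+$ exist. Call $\omega$ \emph{admissible} if it is an amplitude in the variables
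\begin{equation}\label{vars}
\log\beta_{11},\quad\log\beta_{22},\quad\beta_{12}/P,\quad\beta_{23}/P,\quad\beta_{13}/Q.
\end{equation}
The number of terms in \eqref{Qdef} is then polynomially bounded in $T$ and the height of $h$, so $\cQ(\omega)$ converges absolutely. Theorem \ref{main} will follow from two propositions.

\begin{proposition}\label{P1}
For some admissible $\omega$ we have $|S(N)|^2\lle T^3(PQ)^{-1}|\cQ(\omega)|+T$.
\end{proposition}

\begin{proposition}\label{P2}
For every admissible $\omega$ we have $\cQ(\omega)\lle1$.
\end{proposition}

Write $\cQ=\cQ^0+\cQ^{\ne}$, where the \emph{diagonal} $\cQ^0$ collects the $\gamma$ with last row $(0,0,1)$.

\subsection{Sketch of proof}
Take $N=T^3$, and consider the part of $\cQ^{\ne}$ in which $(\beta_{12},\beta_{23},\beta_{13})$ has size $(\delta^{-1},\delta^{-1},\delta^{-2})$. It cuts $u$ into $\delta^{-4}$ pieces of the kind described in Lemma \ref{wkb}. Any two pieces interact through $K^{-1}$ times a Fourier integral operator, where $K=T\delta$. This gives the bound $\delta^{-5}/T$, which suffices for $\delta\ge T^{-1/5}$.

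For smaller $\delta$ we group the pieces into blocks, each parametrised by a plane lattice of mesh $\delta^{1/2}$. Four differencing steps along these lattices lead to operators that move phase space by a little more than $\delta^2\approx K^{-1/2}$. Locally they are translations, and no function correlates with all translates of another at this scale. Only $\beta_{13}$ is allowed to pass the threshold $\delta=T^{-1/5}$. Because of this, the non-degeneracy needed for the differencing has to be checked in just one configuration.

\section{Averaging and Cauchy's inequality}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $\varrho\ge0$ be a fixed non-zero bump function of the variables \eqref{vars}, supported where the diagonal entries are close to $1$. Take a function in $C_c^\infty(\R^3)$ with integral $1$ whose moments of orders $1,\dots,J$ vanish. Let $v_0$ be its dilate with integral $1$ and support of radius $T^{-\eps}$. Define $v$ by
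\[
v(\bar n(x))=T^3P\,v_0(\tilde x),\qquad\tilde x=(Tx_1,Tx_2,TPx_3).
\]
By \eqref{norm}, or its analogue for $\nu=0$, we have $\|\varphi_v\|_2^2\lle T^{3-2\nu}P$. We apply Lemma \ref{zeta} to the vector $v'=\int\varrho(b)\,g_0b\cdot v\,db$, for which
\[
W'=\int\varrho(b)\int_Hv(b^{-1}g_0^{-1}hg_0)\,\sigma(h^{-1})W\,dh\,db .
\]

In the inner integral, change variables by $g_0^{-1}hg_0B=b\bar n(x)B=\bar n(y)B$. Putting $\Delta=b_{11}+b_{12}x_1+b_{13}x_3$, we have
\[
y_1=\frac{b_{22}x_1+b_{23}x_3}\Delta,\qquad y_3=\frac{b_{33}x_3}\Delta,\qquad
y_2=\frac{b_{33}x_2-y_3(b_{12}+b_{13}x_2)}{b_{22}+b_{23}x_2-y_1(b_{12}+b_{13}x_2)}.
\]
So $Ty$, and hence $T(h-1)$, is bounded together with its derivatives in $\tilde x$ for $|\tilde x|\le1$. The inner integral becomes $\int v_0(\tilde x)j_b(\tilde x)\sigma(h^{-1})W\,d\tilde x$. Here $j_b$ has bounded derivatives, and $j_b(0)$ is a constant times a fixed character of $b$.

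Now expand $j_b(\tilde x)\sigma(h^{-1})W$ to order $J$ in $\tilde x$. By the moment conditions, $W'=c\,(W+W'')$, where $|c|\asymp P^2Q$ and the $m$-th Sobolev norm of $W''$ is $O(T^{m-\eps J})$. For large $J$ the vector $W''$ may be ignored in \eqref{unfoldRS}. For $0\le\Re s\le1$, Stirling's formula gives
\[
\gamma(\tfrac12-s,\sigma)=\epsilon_\sigma T^{2s}\big(1+O((1+|s|)^3/T)\big),\qquad|\epsilon_\sigma|=1.
\]
Thus \eqref{unfoldRS}, Lemma \ref{zeta} and Mellin inversion yield
\begin{equation}\label{period}
\Big|\int_{\Gamma_H\backslash H}\varphi_{v'}(zh)u(h)\,dh\Big|\asymp P^2Q\,T^{-\nu}\,\big|S(N)+O(N^{1/2+\eps}/T)\big| .
\end{equation}

Define $\Psi_0(zhg_0b)=u(h)\varrho(b)$, extend it by zero to $G$, and put $\Psi(g)=\sum_{\gamma\in\Gamma_H\backslash\Gamma}\Psi_0(\gamma g)$. The integral in \eqref{period} equals $\int_{\Gamma\backslash G}\varphi_v\Psi$, so its modulus is at most $\|\varphi_v\|_2\|\Psi\|_2$. Unfolding gives
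\[
\|\Psi\|_2^2=P^2Q\,\cQ(\omega),\qquad\omega(\beta)=(P^2Q)^{-1}\int\varrho(\beta b)\varrho(b)\,db.
\]
This $\omega$ is admissible because $P^2\le Q$, and the proposition follows.
\end{proof}

\section{Analysis of the diagonal}

The cosets in $\cQ^0$ are represented by $\gamma_\mm=\left(\begin{smallmatrix}1_2&-\mm\\0&1\end{smallmatrix}\right)$ with $\mm\in\Z^2$. Matrix multiplication shows that for $\gamma=\gamma_\mm$ in \eqref{Qdef},
\begin{equation}\label{transl}
h'=h\begin{pmatrix}1/y&x\\0&y\end{pmatrix},\qquad\beta=\begin{pmatrix}1&0&0\\0&y&-x\\0&0&1/y\end{pmatrix},\qquad\text{where }\binom{x}{y-1}=X^{-1/2}h^{-1}\mm .
\end{equation}

\begin{lemma}\label{diagonal}
For admissible $\omega$ we have $\cQ^0(\omega)\lle1$.
\end{lemma}

\begin{proof}
Replace $h$ by $h\diag(1/r,r)$, and average over $r$ near $1$ against a fixed bump function. With $\rho=r+y-1$, the pair $(x,y)$ becomes $(rx,\rho/r)$ and $h'$ becomes $hn(x/\rho)\diag(1/\rho,\rho)$. For given $h$ and $\mm$, the averaged term is therefore the value at $(h,h)$ of the cusp form attached to the vector
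\[
(t,t')\longmapsto\int W(t/r^2)\,\overline{W(t'/\rho^2)}\,e(t'x/\rho)\,\amp(r)\,dr
\]
of $\sigma\otimes\bar\sigma$. Here $\amp$ is an amplitude, and $\rho\asymp1$ on its support. Since $t'\asymp T$, integration by parts in $r$ shows that this vector is negligible unless $|x|\le T^{\eps-1}$.

For the remaining terms, use $2|u(h)u(h')|\le|u(h)|^2+|u(h')|^2$ and undo the averaging. The involution $(h,\mm)\mapsto(h',-\mm)$ has bounded Jacobian and sends $(x,y)$ to $(-x,1/y)$. So it suffices to treat $|u(h)|^2$. The point $h^{-1}\mm$ lies in a rectangle of area $O(XT^{\eps-1})=O(T^\eps)$ centred at the origin. Lemma \ref{siegel} completes the proof.
\end{proof}

\section{Analysis of the off-diagonal}

\subsection{Dyadic decomposition}
Put $|\beta|=(\beta_{12}^4+\beta_{23}^4+\beta_{13}^2)^{1/4}$ and $d_\delta=\diag(1/\delta,1,\delta)$. Let $\delta_0$ and $c_0$ be small constants, to be fixed in Section \ref{end}. Decompose smoothly
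\[
\omega=\omega_1+\sum_\delta\omega_\delta .
\]
Here $\omega_1$ is supported in $|\beta|\ll1$, the parameter $\delta$ runs over dyadic numbers with $Q^{-1/2}\ll\delta\le\delta_0$, and $\omega_\delta$ is supported in $1\le\delta|\beta|\le4$.

Put $\tilde\omega(\beta)=\omega_\delta(d_\delta\beta d_\delta^{-1})$ and $K=T\delta$. For $\delta\le\delta_0$, the function $\tilde\omega$ is supported in a fixed compact set $\mathcal A\subset B^+$ \emph{which contains no diagonal matrix}. There are two cases.

\emph{Case 1: $\delta\ge c_0/P$.} Then $\tilde\omega$ is an amplitude. We put $\zeta=0$.

\emph{Case 2: $\delta<c_0/P$.} Apply Fourier inversion to $\omega$ in $\beta_{12}$ and $\beta_{23}$. Up to a negligible error, $\tilde\omega$ becomes a superposition, of total mass $O(1)$, of functions
\[
\amp(\beta)\,e\big(K(\zeta_1\beta_{12}+\zeta_2\beta_{23})\big),\qquad|\zeta|\le T^{-1/2},
\]
where the amplitude $\amp$ is supported in $\mathcal A\cap\{\beta_{12}\ll c_0\}$. We may assume that $\tilde\omega$ is one such function.

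\subsection{Sheets and blocks}
In this subsection $\delta=1$ is also allowed. Fix $\chi\in C_c^\infty(B^+)$ with integral $1$. Fix also a compact neighbourhood $\mathcal C$ of $\operatorname{supp}\chi\cup\mathcal A\operatorname{supp}\chi$; if $\delta=1$, replace $\mathcal A$ here by a fixed compact set supporting $\omega_1$.

A \emph{sheet} over $g\in G$ is a coset $i=\Gamma_H\gamma_i$ such that
\[
\gamma_ig=zh_ig_0d_\delta b_i,\qquad h_i\in H,\quad b_i\in\mathcal C.
\]
Left translation by $d_\delta$ multiplies $db$ by $\delta^{-4}$. Hence
\begin{equation}\label{unfold}
\delta^4\int_{\Gamma\backslash G}\sum_i\Theta(h_i,b_i)\,dg=\int_{\Gamma_H\backslash H}\int_{\mathcal C}\Theta(h,b)\,db\,dh
\end{equation}
for any integrable or non-negative $\Theta$.

As coordinates on $B^+$ we use the first row $w=e_1^tb$ and the pair $\br\in\R^2$ formed by the last two entries of $b^{-1}e_3$. We have $w_i=\delta X^{1/3}e_3^t\gamma_ig$. So $w_i=w_j$ exactly when $\gamma_j\gamma_i^{-1}$ has last row $(0,0,1)$, and \eqref{unfold} gives
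\begin{equation}\label{pairs}
\cQ^{\ne}(\omega_\delta)=\delta^4\int_{\Gamma\backslash G}\sum_{w_i\ne w_j}u(h_i)\overline{u(h_j)}\,\chi(b_i)\,\tilde\omega(b_jb_i^{-1})\,dg .
\end{equation}
The sheets with a given $w$ form a \emph{block}. Let $\mathcal N_i$ be the size of the block of $i$, and $\mathcal N_i'$ the number of other blocks over $g$. Let $\Lambda_h=\diag(\delta,1)h^{-1}\Z^2$, and write the length of its shortest vector as $(\delta/Y(h))^{1/2}$. Then $Y(h)\gg1$. Put
\[
M=X/\delta,\qquad M'=\delta^{-3}/X,\qquad\text{so that }MM'=\delta^{-4}.
\]

\begin{lemma}\label{count}
Let $i$ be a sheet and $Y=Y(h_i)$. The points $\br_j$ of its block are distinct. They lie in a translate of a lattice whose successive minima are $\asymp(MY)^{-1/2}$ and $\asymp(Y/M)^{1/2}$. Moreover
\[
\mathcal N_i\lle M+\sqrt{MY},\qquad\mathcal N_i'\ll\min\big(M'+\sqrt{M'Y},\,M'Y\big),\qquad\mathcal N_i\mathcal N_i'\lle\delta^{-4}Y.
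\]
\end{lemma}

\begin{proof}
If $\gamma_j=\gamma_\mm\gamma_i$, then \eqref{transl} gives $b_j^{-1}e_3=b_i^{-1}(0,\delta x,y)^t$, where $(\delta x,y-1)\in X^{-1/2}\Lambda_{h_i}$. This proves the claims on the $\br_j$ and on $\mathcal N_i$.

For a sheet $j$ in another block, let $(m_1,m_2,m_3)$ be the last row of $\gamma_j\gamma_i^{-1}$, and put $(y_1,y_2)=X^{1/2}(m_1,m_2)h_i$. Then
\[
w_jb_i^{-1}=(m_3-y_2,\ \delta y_1,\ \delta^2y_2).
\]
This vector is bounded and its first entry is positive. Hence $(m_1,m_2)\ne0$, and this pair leaves $O(1)$ choices for $m_3$. Further, $X^{-1/2}(\delta y_2,-y_1)$ is a non-zero point of $\Lambda_{h_i}$ of length $O(\delta^{-1}X^{-1/2})$. There are $O(M'+\sqrt{M'Y})$ such points, and none unless $M'Y\gg1$. This bounds $\mathcal N_i'$. The last estimate follows since $1\lle M$ and $MM'\ge1$.
\end{proof}

Lemma \ref{siegel}, applied to an ellipse of area $\pi/Y_0$, gives
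\begin{equation}\label{mass}
\int_{Y(h)\ge Y_0}|u(h)|^2dh\lle Y_0^{-1}\min(1,T^2/Y_0).
\end{equation}
Take $\delta=1$ in \eqref{pairs}, and bound $|u(h_i)u(h_j)|$ by the sum of the squares. We obtain
\begin{equation}\label{small}
\cQ^{\ne}(\omega_1)\lle\int_{\Gamma_H\backslash H}|u(h)|^2Y(h)\,dh\lle1 .
\end{equation}

\subsection{Reduction to operators}
From now on $\delta\le\delta_0$. A computation gives
\[
\iota_\delta(y):=(g_0d_\delta)^{-1}h_\delta(y)g_0d_\delta=
\begin{pmatrix}1&0&0\\y_1&\frac{1-\delta^2y_1y_2}{1-\delta^2y_3}&-\delta^2y_1\\y_3&y_2&1-\delta^2y_3\end{pmatrix}.
\]
This extends smoothly to $\delta=0$, where it equals $\bar n(y)$. For $b\in\mathcal C$ and $x$ in a small fixed ball, we may thus write
\[
b\,\bar n(x)=\iota_\delta(y)\,b(x),\qquad b(x)\in B^+,
\]
with $y$ and $b(x)$ smooth in $(b,x,\delta)$. Put $\Phi_b(x,\eta)=\Phi(y,\eta;\delta)$.

In \eqref{pairs}, replace $g$ by $g\bar n(x)$ and average smoothly over $x$. This replaces $(h_i,b_i)$ by $(h_ih_\delta(y),b_i(x))$. Put $F_i=F_{h_i}$. By Lemma \ref{wkb}, up to a negligible error,
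\begin{equation}\label{ops}
\cQ^{\ne}(\omega_\delta)=\frac{\delta^4}K\int_{\Gamma\backslash G}\sum_{w_i\ne w_j}\langle U(b_i,b_j)F_i,F_j\rangle\,dg .
\end{equation}
Here $U(b,b')F(\eta')=K^2\iint e(K\phi)\,\amp\,F(\eta)\,dx\,d\eta$, with
\begin{equation}\label{phase}
\phi=\Phi_b(x,\eta)-\Phi_{b'}(x,\eta')+\zeta_1\beta_{12}+\zeta_2\beta_{23},\qquad\beta=b'(x)b(x)^{-1}.
\end{equation}
The amplitude is supported where $\beta\in\mathcal A$, and in Case 2 also $\beta_{12}\ll c_0$.

We have $Y(hn(\delta r))\asymp Y(h)$ for bounded $r$. So \eqref{mass} also holds with $\|F_h\|_2^2$ in place of $|u(h)|^2$. Define
\[
\mathcal E(Y_0)=\delta^4\int_{\Gamma\backslash G}\sum_{Y(h_i)\ge Y_0}\mathcal N_i\mathcal N_i'\|F_i\|^2dg.
\]
Using \eqref{unfold} and Lemma \ref{count}, and summing over dyadic ranges of $Y$, we find
\begin{gather}
\delta^4\int_{\Gamma\backslash G}\sum_i\mathcal N_i'\|F_i\|^2dg\lle M',\qquad\mathcal E(0)\lle\delta^{-4},\label{E0}\\
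\mathcal E(Y_0)\lle\frac{\delta^{-4}}{Y_0}+\frac{M\sqrt{M'}+M'\sqrt M}{\sqrt{Y_0}}+\delta^{-2}.\label{E1}
\end{gather}

\section{Analysis of the phase function}

Throughout this section $\delta=0$ and $\zeta=0$ in \eqref{phase}. Then $\Phi_b(x,\eta)=y_1\eta+\varsigma y_2/\eta$, where $b\bar n(x)B=\bar n(y)B$. We regard it as a function of the flag $\bar n(x)B$. Its differential is encoded by the traceless matrix $\tau$ for which the derivative along the action of any $A\in\mathfrak{sl}_3$ is $\operatorname{tr}(\tau A)$. Since $\bar n(y)\mapsto y_1\eta+\varsigma y_2/\eta$ is a homomorphism,
\begin{equation}\label{tau}
b\tau b^{-1}=\bar n(y)\,\tau_\eta\,\bar n(y)^{-1},\qquad\tau_\eta=\eta E_{12}+\varsigma\eta^{-1}E_{23}.
\end{equation}
This matrix has the same entries above the diagonal as $\tau_\eta$, and its middle entry is $\eta\,\partial_\eta\Phi_b$. With $w=e_1^tb$ and $w^*=b^{-1}e_3$, it follows that
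\begin{equation}\label{moments}
\tau^3=0,\qquad ww^*=0,\qquad w\tau w^*=0,\qquad w\tau^2w^*=\varsigma .
\end{equation}

A point is stationary exactly when $(b,\eta)$ and $(b',\eta')$ give the same $\tau$. In that case \eqref{moments} also holds for the vectors $w',w'^*$ of $b'$. Both $w$ and $w^*$ are cyclic for $\tau$. Comparing the two sets of relations, we can write
\[
w'=w\,q(\tau),\qquad w'^*=q(\tau)^{-1}w^*,\qquad q(\tau)=q_0\exp(s_1\tau+s_2\tau^2),\quad q_0\ne0.
\]
Equivalently, $e_1^t\beta=e_1^tq(\tau_\eta)$ and $\beta^{-1}e_3=q(\tau_\eta)^{-1}e_3$. Therefore
\begin{equation}\label{s}
\beta_{12}=q_0\eta s_1,\qquad\text{and}\qquad(s_1,s_2)\ne(0,0)\ \text{ if }\beta\in\mathcal A .
\end{equation}
The numbers $m_l=w\tau^lw'^*$ and $m_l'=w'\tau^lw^*$ vanish for $l\ge3$, and
\begin{equation}\label{ml}
(m_0,m_1,m_2)=\varsigma q_0^{-1}(\tfrac12s_1^2-s_2,\,-s_1,\,1),\qquad(m_0',m_1',m_2')=\varsigma q_0(\tfrac12s_1^2+s_2,\,s_1,\,1).
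\end{equation}

\begin{lemma}\label{transv}
Condition \eqref{graph} holds at every stationary point with $\beta\in\mathcal A$.
\end{lemma}

\begin{proof}
Suppose that $(\dot x,\dot\eta')\ne0$ is in the kernel. Then $\dot x\ne0$, because $\phi_{x\eta'}\ne0$. The variation $\dot x$ multiplies $\bar n(y)$ on the left by a strictly lower triangular $A_0\ne0$. By \eqref{tau} it changes $\tau$ by $[A,\tau]$, where $A=b^{-1}A_0b$.

The equation $\phi_{\eta x}\dot x=0$ places $A_0$ in the span of $E_{31}$ and $\varsigma\eta^{-1}E_{21}+\eta E_{32}$. Equivalently, $A$ lies in the span of
\[
A_1=w^*w,\qquad A_2=\tau w^*w+w^*w\tau.
\]
The remaining equations say that the point stays stationary to first order. Hence $w'[A,\tau^l]w'^*=0$ for $l=1,2$. But by \eqref{ml},
\[
\big(w'[A_j,\tau^l]w'^*\big)_{j,l}=
\begin{pmatrix}m_0'm_1-m_1'm_0&m_0'm_2-m_2'm_0\\m_0'm_2-m_2'm_0&m_1'm_2-m_2'm_1\end{pmatrix}
=\begin{pmatrix}-s_1^3&2s_2\\2s_2&2s_1\end{pmatrix}.
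\]
Its determinant $-2s_1^4-4s_2^2$ is non-zero by \eqref{s}. So $A=0$, a contradiction.
\end{proof}

Write $(w,\br)$ and $(w',\bc)$ for the coordinates of $b$ and $b'$. For $\bu\in\R^2$, let $\mathcal H_\bu(\xi,\bc)$ be the derivative of $\phi$ with respect to $\br$ in the direction $\bu$, restricted to the stationary set. Let $\partial_\bv$ denote a directional derivative in $\bc$.

\begin{lemma}\label{nondeg}
At every stationary point with $\beta\in\mathcal A$ and $\beta_{12}=0$, there are $\bu,\bv\in\R^2$ such that
\begin{equation}\label{jac}
\det\big(\partial_\bc\partial_\xi\,\partial_\bv^3\mathcal H_\bu\big)\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{s} we have $s_1=0\ne s_2$. So $m_1=m_1'=0$ and $m_0m_0'\ne0$ at the given point. Choose $\bu$ so that $(\partial_\bu b)b^{-1}=E_{22}-E_{33}$; this variation fixes $w$. Conjugating by $b$, we may assume that $w=e_1^t$, $w^*=e_3$ and
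\[
\tau=\begin{pmatrix}-t-\alpha&\eta&0\\ *&t&\varsigma/\eta\\ *&*&\alpha\end{pmatrix},\qquad\mathcal H_\bu=t-\alpha .
\]
We may use $(\eta,t)$ in place of $\xi$.

Conjugation by a fixed $\bar n(y)$ preserves this shape. It adds functions of $\eta$ to $t$ and to $\alpha$, so it does not affect \eqref{jac}. Since $m_0m_0'\ne0$, we can use it to arrange that
\[
w'=m_0'e_3^t,\qquad m_0'w'^*=(c_1,c_2,0)^t,
\]
with $c_1\ne0$ and $c_2=0$ at the given point. Here $(c_1,c_2)$ is an invertible linear function of $\bc$. The equations $m_1=m_1'=0$ say that $t=\alpha=0$ at that point.

For nearby $\bc$, conjugate further by $1-(c_2/c_1)E_{21}$. This makes $w'^*$ a multiple of $e_1$, leaves $\alpha$ unchanged, and replaces $t$ by
\[
t'=t-\eta c_2/c_1 .
\]
Put $A=\tau_{12}\tau_{21}$ and $C=\tau_{23}\tau_{32}$. The relations \eqref{moments} for $w',w'^*$ now read $\tau_{31}=0$ and $AC=1/c_1$. Since $\tau$ is nilpotent,
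\[
A+C=-(t'^2+t'\alpha+\alpha^2),\qquad(t'+\alpha)C-\alpha A=\alpha t'(t'+\alpha).
\]
Eliminating $A$ gives $(2\alpha+t')C=-\alpha^3$. As $C\ne0$ and $\alpha$ is small, $\alpha=O(t')$. Then $C=\pm|c_1|^{-1/2}+O(t'^2)$, and consequently
\[
\alpha=-\frac{t'}2\pm\frac{|c_1|^{1/2}}{16}\,t'^3+O(t'^4).
\]
At $t=0$ we deduce
\[
\partial_t\alpha=-\frac12\pm\frac{3\eta^2}{16}|c_1|^{-3/2}c_2^2+O(c_2^3),\qquad\partial_\eta\alpha=\frac{c_2}{2c_1}+O(c_2^3).
\]

Let $R_1(\bv)$ and $R_2(\bv)$ be the quartic terms in the Taylor expansions of these two functions about $(c_1,0)$. The monomial $v_1^2v_2^2$ occurs in $R_1$, whereas $v_1^3v_2$ occurs in $R_2$ and not in $R_1$. Thus $R_1$ and $R_2$ are linearly independent binary forms of the same degree, and their Jacobian is not identically zero. Up to a non-zero factor, this Jacobian is the determinant in \eqref{jac}.
\end{proof}

\section{Van der Corput's method for operators}

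In this section $K$ is a large parameter with $\log K\asymp\log k$. We start with a form of the uncertainty principle. Its proof combines Moyal's identity with the Sobolev argument that Gallagher \cite{Ga} used for the large sieve.

\begin{lemma}\label{uncert}
Let $K^{-1/6}\le\ell\le1$ and $\theta>0$, and put $R=K\theta^2$. Let $\mathcal V_\bc$ be $O(\ell^{-2})$ operators of the form \eqref{KN} and of norm $O(1)$, with phases $\theta\psi_\bc$ and with amplitudes supported in a fixed disc. Suppose that on a larger fixed disc the $\psi_\bc$ have bounded derivatives, and that $|\nabla\psi_\bc-\nabla\psi_{\bc'}|\gg\ell$ there for $\bc\ne\bc'$. Then
\[
\ell^2\Big\|\sum_\bc\mathcal V_\bc\Big\|\lle\ell R^{1/2}+R^{-1/2}.
\]
\end{lemma}

\begin{proof}
The claim is trivial unless $K^\eps\le R\le\ell^{-2}$. In that range $K\theta^3\le1$. Put $\mathsf p=(2\pi iK)^{-1}\partial_x$ and $\mathsf T(\mathbf z)F(x)=e(Kz_1x)F(x+z_2)$.

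Insert in the amplitude a smooth partition of unity $\chi_{x_0}(x)\chi_{p_0}(p)$ at scale $\theta$, with $x_0,p_0\in\theta\Z$. On each square, remove the linear part of $\psi_\bc$ at $(x_0,p_0)$. What remains of $e(K\theta\psi_\bc)\amp$ has $j$-th derivatives $O(\theta^{-j})$. We expand it in a Fourier series, whose coefficients decay rapidly and uniformly in $\bc$. Treating one mode at a time, we absorb it into $\chi_{x_0}$ and $\chi_{p_0}$. It then suffices to bound, for unit vectors $F$ and $F'$,
\[
\sum_{x_0,p_0}\sum_\bc\big|\langle\chi_{x_0}(x)\mathsf T(\mathbf z_\bc)\chi_{p_0}(\mathsf p)F,F'\rangle\big|,\qquad\mathbf z_\bc=\theta\nabla\psi_\bc(x_0,p_0).
\]

Let $\chi^*$ denote cutoffs that are wider by a large constant factor. Since $\mathbf z_\bc\ll\theta$ and $R\ge K^\eps$, the inner product differs negligibly from $I(\mathbf z_\bc)$, where
\[
I(\mathbf z)=\langle\mathsf T(\mathbf z)F_0,F_0'\rangle,\qquad F_0=\chi^*_{x_0}(x)\chi_{p_0}(\mathsf p)F,\qquad F_0'=\chi^*_{p_0}(\mathsf p)\overline{\chi_{x_0}}(x)F' .
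\]
Put $\|F_0\|_*=\sum_{a,b\in\{0,1\}}\theta^{-a-b}\|(x-x_0)^a(\mathsf p-p_0)^bF_0\|$. The cutoffs have bounded overlap, so
\begin{equation}\label{overlap}
\sum_{x_0,p_0}\big(\|F_0\|_*^2+\|F_0'\|^2\big)\ll1 .
\end{equation}

To estimate $|I|$ we may translate and modulate so that $x_0=p_0=0$. Plancherel's theorem gives $\int|I|^2d\mathbf z=K^{-1}\|F_0\|^2\|F_0'\|^2$. Differentiating in $z_1$ or $z_2$ applies $2\pi iK(x-z_2)$ or $2\pi iK\mathsf p$ to $F_0$. Hence, for $a,b\in\{0,1\}$,
\[
\int_{|\mathbf z|\ll\theta}|\partial_1^a\partial_2^bI|^2d\mathbf z\ll(K\theta)^{2a+2b}K^{-1}\|F_0\|_*^2\|F_0'\|^2.
\]
Apply Sobolev's inequality on disjoint squares of side $\asymp\min(\theta\ell,1/(K\theta))$ about the points $\mathbf z_\bc$. This gives
\[
\sum_\bc|I(\mathbf z_\bc)|^2\ll\big(R+R^{-1}\ell^{-2}\big)\|F_0\|_*^2\|F_0'\|^2 .
\]
Cauchy's inequality and \eqref{overlap} finish the proof.
\end{proof}

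\begin{proposition}\label{vdc}
Let a phase $\phi$ as in Subsection \ref{fio} depend smoothly on $\br,\bc\in\R^2$ and on further parameters. Suppose that \eqref{graph} and \eqref{jac} hold at a stationary point. Then this point has a neighbourhood $\mathcal U$, in the space of all variables and parameters, with the following property.

Let $D\ge1$ and $\ell>0$ satisfy
\begin{equation}\label{cond}
K\ell^{10}D^{92}\ll1\ll K\ell^8D^{28}.
\end{equation}
Fix the further parameters. Let $\br$ and $\bc$ run over translates of two lattices, each of covolume $\asymp1/M$ and with second minimum $O(\ell)$. Let $U(\br,\bc)$ have phase $\phi$ and any amplitude vanishing outside $\mathcal U$. Then the operator matrix $(U(\br,\bc))$, from $\bigoplus_\br L^2(\R)$ to $\bigoplus_\bc L^2(\R)$, has norm $\lle M/D$.
\end{proposition}

\begin{proof}
By \eqref{cond} we have $\ell D^{32}\ll1$ and $K^{-1/6}\le\ell\ll K^{-1/10}$. Each lattice has a sublattice of index $\asymp M\ell^2$ with both minima $\asymp\ell$. We split into cosets of these sublattices. It then suffices to show that each resulting matrix $\mathbf U$ satisfies $\ell^2\|\mathbf U\|\lle1/D$.

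The sublattices contain vectors of length $\asymp\ell$ within any fixed angle of any direction. Condition \eqref{jac} is open and homogeneous in $\bu$ and $\bv$. So we may assume that $\ell\bu$ and $\ell\bv$ belong to the respective sublattices, with $|\bu|,|\bv|\asymp1$. If $\mathcal U$ is small, the map $\bc\mapsto\partial_\xi\partial_\bv^3\mathcal H_\bu$ is uniformly bi-Lipschitz near $\mathcal U$.

For a family of operators $\mathcal V(\bc)$ write $\mathcal M(\mathcal V)=\ell^2\|\sum_\bc\mathcal V(\bc)\|$. Divide the points $\br$ into $O(\ell^{-2}D^{-2})$ progressions with step $\ell\bu$ and at most $D^2$ terms. Let $\mathbf U_a$ be the corresponding submatrices. Then $\|\mathbf U\|^2\le\sum_a\|\mathbf U_a^*\mathbf U_a\|$. Schur's test gives, for some $\br$,
\begin{equation}\label{step1}
(\ell^2\|\mathbf U\|)^2\ll D^{-2}+D^{-2}\sum_{0<|n_1|\le D^2}\mathcal M(\mathcal V_{n_1}),
\end{equation}
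where $\mathcal V_{n_1}(\bc)=U(\br+n_1\ell\bu,\bc)^*U(\br,\bc)$.

Next put $\Delta_n\mathcal V(\bc)=\mathcal V(\bc+n\ell\bv)^*\mathcal V(\bc)$. Suppose that the $\mathcal V(\bc)$ have norm $O(1)$ and vanish for $\bc$ outside a bounded set. Average the vectors $\mathcal V(\bc)F$ over shifts of $\bc$ by multiples of $\ell\bv$, and apply Cauchy's inequality in $\bc$. This gives van der Corput's inequality
\begin{equation}\label{step2}
\mathcal M(\mathcal V)^2\ll J^{-1}+J^{-1}\sum_{0<|n|\le J}\mathcal M(\Delta_n\mathcal V)\qquad(1\le J\le1/\ell).
\end{equation}
Apply it to \eqref{step1} with $J=D^4$, $D^8$ and $D^{16}$ in turn. We get
\begin{equation}\label{step3}
(\ell^2\|\mathbf U\|)^{16}\ll D^{-16}+D^{-30}\sum_{\mathbf n}\mathcal M(\mathcal V_{\mathbf n}),\qquad\mathcal V_{\mathbf n}=\Delta_{n_4}\Delta_{n_3}\Delta_{n_2}\mathcal V_{n_1},
\end{equation}
where $0<|n_j|\le D^{2^j}$ for $1\le j\le4$.

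By Lemma \ref{calculus}(b), $\mathcal V_{\mathbf n}(\bc)$ is a Fourier integral operator. Its symplectic map depends smoothly on $\bc$ and on the four numbers $t_j=n_j\ell\ll\ell^{1/2}$, and it is the identity whenever one $t_j$ vanishes. It therefore has the form
\[
\xi\longmapsto\xi+t_1t_2t_3t_4\,\Xi(\xi,\bc;t_1,\dots,t_4)
\]
with $\Xi$ smooth. To first order in $t_1$, composing the maps amounts to adding vector fields. By Lemma \ref{calculus}(d), $\Xi(\xi,\bc;0)$ is thus the Hamiltonian vector field of $\pm\partial_\bv^3\mathcal H_\bu$.

Now Lemma \ref{calculus}(c) puts $\mathcal V_{\mathbf n}(\bc)$ in the form \eqref{KN} with phase $\theta\psi_\bc$, where
\[
\theta=\ell^4|n_1n_2n_3n_4|\ll\ell^3,\qquad(-\partial_p\psi_\bc,\partial_x\psi_\bc)=\pm\Xi+O(\theta).
\]
The map $\bc\mapsto\Xi$ is bi-Lipschitz and the points $\bc$ are $\gg\ell$ apart. So Lemma \ref{uncert} applies and gives
\[
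\mathcal M(\mathcal V_{\mathbf n})\lle K^{1/2}\ell^5|n_1n_2n_3n_4|+K^{-1/2}\ell^{-4}|n_1n_2n_3n_4|^{-1}.
\]
The right side of \eqref{step3} is therefore
\[
\lle D^{-16}+K^{1/2}\ell^5D^{30}+K^{-1/2}\ell^{-4}D^{-30}.
\]
By \eqref{cond} this is $O(D^{-16})$.
\end{proof}

\section{Conclusion: Proof of Theorem \ref{main}}\label{end}

\begin{proof}[Proof of Proposition \ref{P2}]
By Lemma \ref{diagonal} and \eqref{small}, it remains to show that \eqref{ops} is $\lle1$ for each $\delta\le\delta_0$.

We first fix the constants. At $\delta=0$ and $\zeta=0$, the points $(b,b',\eta',x,\eta)$ with $\beta\in\mathcal A$ form a compact set. Near a non-stationary point the operator is negligible. At a stationary point Lemma \ref{transv} applies. A finite partition of unity and Lemma \ref{calculus}(a) show that $\|U(b,b')\|\ll1$ once $\delta_0$ is small.

The subset where $\beta_{12}=0$ is also compact. By Lemma \ref{nondeg}, it is covered by finitely many open sets, each of which either has $|\phi_x|\gg1$ or is a neighbourhood as in Proposition \ref{vdc}. The further parameters there are $w,w',\delta,\zeta$. We take $\delta_0$ and $c_0$ so small that these sets cover the support of the amplitude in Case 2.

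\emph{Case 1.} The operator matrix between the blocks of $i$ and $j$ has norm $O(\sqrt{\mathcal N_i\mathcal N_j})$. By Cauchy's inequality and \eqref{E0},
\[
\cQ^{\ne}(\omega_\delta)\ll K^{-1}\mathcal E(0)\lle\delta^{-5}/T\ll P^5/T=1 .
\]

\emph{Case 2.} Put
\[
D=\delta^{-4}/K=\delta^{-5}/T\ge1,\qquad\ell=D\delta^{1/2},\qquad Y_0=M\ell^2=XD^2 .
\]
Since $\delta\gg Q^{-1/2}$, we have
\[
K\ell^{10}D^{92}=\delta D^{101}=\delta^{-504}T^{-101}\ll Q^{252}T^{-101}=1,\qquad K\ell^8D^{28}=D^{35}\ge1 .
\]
Thus \eqref{cond} holds. Call a block \emph{good} if it has a sheet with $Y(h_i)<Y_0$. By Lemma \ref{count}, its lattice then has second minimum $O(\ell)$.

By Proposition \ref{vdc}, the operator matrix between two good blocks has norm $\lle M/D$. By \eqref{E0}, all such pairs contribute
\[
\lle\frac{MM'}{KD}=1
\]
to \eqref{ops}. For the other pairs we use the bound $O(\sqrt{\mathcal N_i\mathcal N_j})$ again. We have $1\lle X$, $M'\lle\delta^{-3}$ and $D\ll\delta^{-1/2}$, so \eqref{E1} gives
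\[
\mathcal E(Y_0)\lle\frac{\delta^{-4}}{XD^2}+\frac{\delta^{-2}+M'}{\ell}+\delta^{-2}\lle\frac{\delta^{-4}}{D^2}.
\]
By Cauchy's inequality these pairs contribute
\[
\ll K^{-1}\big(\mathcal E(Y_0)\mathcal E(0)\big)^{1/2}\lle\frac{\delta^{-4}}{KD}=1 .
\]
There are $O(\log T)$ values of $\delta$, so the proposition is proved.
\end{proof}

Propositions \ref{P1} and \ref{P2} give
\[
|S(N)|^2\lle\frac{T^3}{PQ}=T^{3-\frac15-\frac{101}{252}}=T^{\frac{12}5-\frac1{1260}}.
\]
Since $T\asymp k$, Theorem \ref{main} follows from Lemma \ref{afe}. \qed

\end{document}
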